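\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hol}{H\ddot{o}l}
\DeclareMathOperator{\dist}{dist}

\title[Canonical currents and continued fractions]{The regularity of canonical currents on K3 surfaces and continued fractions}
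\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An irrational class on the boundary of the ample cone of a general Wehler K3 surface contains a unique closed positive current, and its potential is continuous.
We compute the modulus of continuity of this potential for every such class, up to constants, in terms of a continued fraction.
The potential is H\"older if and only if the sum of the first $k$ partial quotients is $O(\log q_k)$.
Hence it is not H\"older for Lebesgue-almost every class, which confirms an expectation of Tosatti on limits of Ricci-flat metrics.
We also find the order of magnitude of the best H\"older exponent of every Green current.
The main step is to show, using entire curves and Picard's theorem, that the Lipschitz constant of an automorphism is exponential in its word length.
\end{abstract}

\maketitle

\section{Introduction}

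\subsection{Currents on the boundary of the K\"ahler cone}

\subsubsection{The regularity problem}
Let $(X,\omega)$ be a K3 surface and $\alpha\neq 0$ a nef class with $\alpha^2=0$.
As $t\to 0$, the Ricci-flat metrics in the classes $\alpha+t[\omega]$ subconverge to closed positive currents in $\alpha$.
If the ray of $\alpha$ is rational, then $\alpha$ comes from the base of an elliptic fibration and contains smooth semipositive forms.
If the ray is irrational, it is much less clear how regular a positive current in $\alpha$ can be.

The first examples come from dynamics.
The expanded class of an automorphism of positive entropy contains a unique closed positive current, the Green current, and its potentials are H\"older continuous (Cantat \cite{Cantat}, Dinh--Sibony \cite{DS}).
They need not be smooth \cite{FTrough}.
Tosatti \cite[after Theorem 3.24]{Tosatti} expected H\"older continuity to be special to these examples, and to fail for irrational classes in general.

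\subsubsection{Large automorphism groups}
Suppose that $X$ is projective, has Picard rank at least $3$ and has no $(-2)$-curves.
Filip--Tosatti \cite{FT} proved that every irrational class on the boundary of the ample cone contains a closed positive current with continuous potentials, which they call \emph{canonical}.
By an argument of Sibony--Verbitsky (see \cite{FT,SSV}) it is the only positive current in its class.
Cantat--Dujardin \cite[Theorem D]{CD} obtained H\"older potentials for the classes that are typical for a random walk on the automorphism group.
For the surfaces considered below these classes form a Lebesgue null set, as observed in \cite{FT} on the basis of \cite{GMT}.

In the other direction, Cao \cite{Cao} recently gave examples in which the limit current of a parabolic automorphism is not H\"older.
That current lies in a rational class, which also has smooth representatives.
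To our knowledge, it remained open whether the current in a Lebesgue-typical class is H\"older.

\subsection{Wehler surfaces}

\subsubsection{The surfaces}
A Wehler surface is a smooth surface $X\subset(\P^1)^3$ of degree $(2,2,2)$.
The three projections $\pi_i\colon X\to\P^1$ are genus one fibrations, with fiber classes $E_i$.
Let $\sigma_i$ be the involution of $X$ that changes only the $i$-th coordinate.
When $\{i,j,k\}=\{1,2,3\}$, the automorphism $\sigma_k\sigma_j$ preserves every fiber of $\pi_i$.

\begin{definition}[General surfaces]
\label{def:general}
A fiber of $\pi_i$ is \emph{loxodromic} if its only singularity is a node and the derivative of $\sigma_k\sigma_j$ at the node has an eigenvalue of modulus different from $1$.
We call $X$ \emph{general} if $\NS(X)=\Z E_1\oplus\Z E_2\oplus\Z E_3$ and each $\pi_i$ has at least three loxodromic fibers.
\end{definition}

These conditions hold outside a countable union of proper real algebraic subsets of the parameter space (Proposition \ref{prop:generic}).
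From now on $X$ is general.

\subsubsection{Slopes}
A \emph{boundary class} is a nonzero nef class $\alpha\in\NS(X)_\R$ with $\alpha^2=0$.
If its ray is irrational, then after scaling $\alpha$ the three numbers $\sqrt{\alpha\cdot E_i}$ are $x$, $1$ and $1+x$ in some order, for a unique irrational $x\in(0,1)$; see \S\ref{sssec:roots}.
We then say that $\alpha$ is \emph{normalized}, of \emph{slope} $x$.

Write $x=[0;a_1,a_2,\dots]$.
Let $q_k$ be the denominators of the convergents, with $q_{-1}=0$ and $q_0=1$, and put $n_k=a_1+\dots+a_k$.
Each $n\geq 1$ is uniquely of the form $n=n_k+j$ with $k\geq0$ and $1\leq j\leq a_{k+1}$, and we set
\begin{equation}
\label{eq:delta}
\delta_n(x):=\frac{1}{q_k(jq_k+q_{k-1})}.
\end{equation}
This is the length of the $n$-th interval containing $x$ in the Farey subdivision of $[0,1]$ by successive mediants.

\subsubsection{Potentials}
Let $\omega_i=\pi_i^*\omega_{FS}$, normalized to lie in the class $E_i$.
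We measure distances with the K\"ahler form $\omega=\omega_1+\omega_2+\omega_3$, and represent classes by $\Theta(\sum c_iE_i):=\sum c_i\omega_i$.
The canonical current in an irrational boundary class is $T_\alpha=\Theta(\alpha)+dd^c\vp_\alpha$, where $\vp_\alpha$ has mean zero for the canonical volume form of $X$.
For normalized $\alpha$ we define
\[
m_\alpha(r):=r+\sup_{\dist(p,p')\leq r}|\vp_\alpha(p)-\vp_\alpha(p')|.
\]
The term $r$ makes $m_\alpha$ independent of the smooth representatives, up to a bounded factor.

\subsection{The main result}

\begin{theorem}[Modulus of continuity]
\label{thm:main}
Let $X$ be a general Wehler surface.
There is $C\geq1$ such that for every normalized irrational boundary class $\alpha$, of slope $x$, and every $n\geq1$ we have
\begin{align}
\label{eq:upper}
m_\alpha\big(e^{-Cn}\big)&\leq C\,\delta_n(x),\\
\label{eq:lower}
m_\alpha\big(e^{-n/C}\big)&\geq C^{-1}\delta_n(x).
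\end{align}
\end{theorem}

Let $\Hol(\alpha)\in[0,1]$ be the supremum of the H\"older exponents of $\vp_\alpha$, so that $\Hol(\alpha)=0$ exactly when $\vp_\alpha$ is not H\"older.

\begin{theorem}[H\"older criterion]
\label{thm:holder}
There is $C\geq1$, depending only on $X$, such that
\[
C^{-1}\vartheta(x)\leq\Hol(\alpha)\leq C\,\vartheta(x),
\qquad\text{where}\quad
\vartheta(x):=\liminf_{k\to\infty}\frac{\log q_k}{a_1+\dots+a_k}.
\]
In particular, $\alpha$ contains a closed positive current with H\"older potentials if and only if $a_1+\dots+a_k=O(\log q_k)$.
\end{theorem}

The criterion is the same for all general $X$.
We do not compute the exponent $\Hol(\alpha)$ exactly, and we do not treat surfaces that fail Definition \ref{def:general}.

\subsection{Typical and extreme classes}

\begin{corollary}[Typical classes]
\label{cor:typical}
The slopes for which $\vp_\alpha$ is H\"older form a set of Lebesgue measure zero and Hausdorff dimension one.
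For almost every slope the following hold.
\begin{enumerate}
\item For every $\ve>0$ and all sufficiently large $\ell$,
\[
\exp\Big(-\frac{C\ell}{\log\ell}\Big)\leq m_\alpha(e^{-\ell})\leq\exp\Big(-\frac{\ell}{(\log\ell)^{1+\ve}}\Big).
\]
\item If $\Theta(\alpha)+t\omega+dd^c\vp_t$ is the Ricci-flat metric in $\alpha+t[\omega]$, with $\vp_t$ of mean zero, then $\norm{\vp_t}_{C^{\nu}}\to\infty$ as $t\to0$, for every $\nu>0$.
\end{enumerate}
\end{corollary}

By \cite{FT}, the potentials $\vp_t$ do stay bounded in $C^0$.
The next statement gives the best modulus of continuity that is valid for all classes.

\begin{corollary}[Optimal modulus and oscillation]
\label{cor:optimal}
We have $m_\alpha(r)\leq C/\log(1/r)$ for all normalized irrational $\alpha$ and all $r\leq1/2$.
Moreover, there is $c>0$ with the following property.
For every positive function $\mu(r)=o(1/\log(1/r))$ there is an $\alpha$ such that $m_\alpha(r)\leq r^c$ along one sequence $r\to0$, while $m_\alpha(r)/\mu(r)\to\infty$ along another.
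\end{corollary}

\subsection{Automorphisms}
The group $\Gamma=\langle\sigma_1,\sigma_2,\sigma_3\rangle$ is a free product of three copies of $\Z/2$, see \cite{CO}.
For $w\in\Gamma$ let $|w|$ be its word length, and let $L(w)=\max_X\norm{Dw}$ be its Lipschitz constant.
The lower bound \eqref{eq:lower} rests on the following result.

\begin{theorem}[Derivatives and word length]
\label{thm:lipschitz}
There is $C\geq 1$ such that
\[
C^{-1}e^{|w|/C}\leq L(w)\leq e^{C|w|}\qquad\text{for all }w\in\Gamma.
\]
\end{theorem}

This growth is not detected by cohomology, where the norm of $w$ can be as small as $|w|^2$.
For $f\in\Gamma$ let $\ell(f)$ be the least length of a conjugate of $f$.

\begin{corollary}[Green currents]
\label{cor:green}
If $f\in\Gamma$ has topological entropy $h(f)>0$, then the supremum of the H\"older exponents of the potentials of its Green current lies between $C^{-1}h(f)/\ell(f)$ and $C\,h(f)/\ell(f)$.
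In particular, no single H\"older exponent works for all Green currents on $X$.
\end{corollary}

\subsection{Idea of proof}

\subsubsection*{Cusp excursions}
The group $\Gamma$ acts on the projectivized ample cone, which is a hyperbolic plane, as the reflection group of an ideal triangle.
As in \cite{FT}, we follow the geodesic ray that ends at $\alpha$.
Its $k$-th cusp excursion corresponds to an alternating word of length $a_k$.
After $k$ excursions the class has been contracted by $q_k^{-2}$, using a word of length $n_k$.
Comparing these two rates gives \eqref{eq:upper}.

\subsubsection*{Nodal fibers}
A long excursion is a high power of a translation along an elliptic fibration.
It expands exponentially near a loxodromic fiber, but only in an exponentially thin neighborhood of that fiber.
For \eqref{eq:lower} we must show that the expansions coming from different excursions multiply along a single orbit.
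Looking at one excursion at a time is not enough, because the criterion involves the sum of the partial quotients.

\subsubsection*{Entire curves}
We rescale at a point where the derivative is largest, as in Brody's lemma \cite{Brody}, and obtain an entire curve.
The canonical currents prevent this curve from lying in a fiber of the next fibration.
By Picard's theorem it therefore crosses one of three loxodromic fibers, and there the next excursion expands it further.

\section{Notation and the Euclidean algorithm}
\label{sec:notation}

\paragraph{Outline of section}
We check that almost every Wehler surface is general, and we identify the action of $\Gamma$ on boundary classes with the subtractive Euclidean algorithm.

We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$ with $C$ depending only on $X$, and $A\asymp B$ if $A\lesssim B\lesssim A$.
We fix a norm on $\NS(X)_\R$.
On the nef cone it is comparable to $|\alpha|:=\alpha\cdot[\omega]$.

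\subsection{General surfaces}

\begin{proposition}[Genericity]
\label{prop:generic}
Outside a countable union of proper real algebraic subsets of the space $P$ of forms of degree $(2,2,2)$, the surface $X$ is general.
\end{proposition}

\begin{proof}
The condition on $\NS(X)$ holds outside countably many proper subvarieties by the Noether--Lefschetz theorem, see \cite[\S3]{CD}.

Suppose a fiber of $\pi_1$ has a node at $y=z=0$, with equation $ay^2+byz+cz^2+\cdots$ and $ac\neq0$.
Then $(y,z)$ are local coordinates on $X$.
The two involutions that preserve the fiber fix the node, with derivatives
\[
(y,z)\mapsto(-y-\tfrac ba z,\,z),\qquad (y,z)\mapsto(y,\,-z-\tfrac bc y).
\]
Their product has determinant $1$ and trace $b^2/(ac)-2$.
So the eigenvalue condition holds exactly when $b^2/(ac)\notin[0,4]$.

The singular forms of degree $(2,2)$ make up an irreducible hypersurface.
Its general member has a single node, with $ac\neq0$, and $b^2/(ac)$ is a nonconstant rational function on it.
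Thus the singular forms that are not loxodromic lie in a semialgebraic set of real codimension at least $3$ in the space of all forms of degree $(2,2)$.
For each $t\in\P^1$, restriction to the fiber over $t$ is a linear surjection from $P$ to that space.
Since $t$ has two real parameters, the surfaces with a singular fiber that is not loxodromic lie in a semialgebraic subset of $P$ of positive codimension.
For the remaining smooth surfaces, each $\pi_i$ has $\chi(X)=24$ loxodromic fibers.
\end{proof}

\subsection{The action on boundary classes}

\subsubsection{Setup}
We have $E_i^2=0$ and $E_i\cdot E_j=2$ for $i\neq j$.
All self-intersections are divisible by $4$, so $X$ has no $(-2)$-curves.
Hence all fibers of the $\pi_i$ are irreducible, and the ample cone is a component of $\{\alpha^2>0\}$.
For $\{i,j,k\}=\{1,2,3\}$ we have (see \cite{CO})
\begin{equation}
\label{eq:action}
\sigma_i^*E_j=E_j,\qquad \sigma_i^*E_i=-E_i+2E_j+2E_k.
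\end{equation}
In a word $w=\sigma_{i_n}\cdots\sigma_{i_1}$ we call $i_1$ the \emph{first} letter and $i_n$ the \emph{last} letter.
An \emph{$i$-block} is a nonempty reduced word in the two involutions other than $\sigma_i$.
It preserves every fiber of $\pi_i$.

\subsubsection{Roots}
\label{sssec:roots}
The \emph{roots} of a nef class $\alpha$ are the numbers $r_i=\sqrt{\alpha\cdot E_i}$.
One computes
\[
4\alpha^2=(r_1+r_2+r_3)(-r_1+r_2+r_3)(r_1-r_2+r_3)(r_1+r_2-r_3).
\]
So for a boundary class the largest root is the sum of the other two.
If the roots are $x,1,1+x$, the ray is rational if and only if $x$ is rational.

By \eqref{eq:action}, $\sigma_i$ replaces $r_i^2$ by $2r_j^2+2r_k^2-r_i^2$ and fixes $r_j$ and $r_k$.
For an irrational boundary class this means that $r_i$ is replaced by $|r_j-r_k|$ if it is the largest root, and by $r_j+r_k$ otherwise.
Induction on the length gives the following.

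\begin{lemma}[Going up]
\label{lem:up}
Let $\sigma_{i_n}\cdots\sigma_{i_1}$ be a reduced word, and let $\beta$ be an irrational boundary class whose largest root is not in position $i_1$.
Let $R_l$ be the largest root of $(\sigma_{i_l}\cdots\sigma_{i_1})_*\beta$.
Then no root decreases as $l$ grows, and:
\begin{enumerate}
\item for $l\geq1$ the root $R_l$ is in position $i_l$;
\item $R_l-R_{l-1}$ is at least the smallest root of $\beta$;
\item if $2\leq l<n$ and $i_{l-1}\neq i_{l+1}$, then $R_{l+1}=R_l+R_{l-1}\geq2R_{l-1}$. \qed
\end{enumerate}
\end{lemma}

\subsubsection{Going down}
\label{sssec:down}
Let $\alpha$ be normalized of slope $x$, and repeatedly apply the involution that lowers the largest root.
This produces an infinite reduced word, the \emph{word of $\alpha$}.

Put $\theta_{-1}=1$, $\theta_0=x$ and $\theta_{k+1}=\theta_{k-1}-a_{k+1}\theta_k$.
Recall from \cite{Khinchin} that the $\theta_k$ are positive and decreasing, and that
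\begin{equation}
\label{eq:theta}
a_{k+1}\theta_k\asymp\theta_{k-1}\asymp q_k^{-1},\qquad q_{k+2}\geq2q_k.
\end{equation}
After $n_k+j$ steps, with $0\leq j\leq a_{k+1}$, the roots are
\[
\theta_{k-1}-(j-1)\theta_k,\qquad\theta_{k-1}-j\theta_k,\qquad\theta_k.
\]
Let $w_k\in\Gamma$ be given by the first $n_k$ letters, put $\alpha_k=(w_k)_*\alpha$, and let $i(k)$ be the position of the smallest root $\theta_k$ of $\alpha_k$.
From the list of roots we read off:
\begin{itemize}
\item $w_{k+1}=b_{k+1}w_k$, where $b_{k+1}$ is an $i(k)$-block of length $a_{k+1}$;
\item for $k\geq1$, the last letter of $w_k$ is $i(k)$;
\item $|\alpha_k|\asymp\theta_{k-1}^2\asymp q_k^{-2}$ and $\alpha_{k+1}\cdot E_{i(k)}=\theta_k^2$.
\end{itemize}
Finally, induction gives $q_k\leq2^{n_k}$ and $q_k+q_{k-1}\geq n_k+1$.
So for $n=n_k+j$ as in \eqref{eq:delta},
\begin{equation}
\label{eq:delta_bounds}
\delta_n\asymp\frac1{jq_k^2},\qquad 4^{-n}\lesssim\delta_n\leq\frac1n.
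\end{equation}

\section{Twists along an elliptic fibration}
\label{sec:twists}

\paragraph{Outline of section}
We compute the effect of one block on potentials.
The leading term is a function on the base of the fibration, and we find its singularity at a loxodromic fiber.

\subsection{The potential of a block}

\subsubsection{Setup}
For $w\in\Gamma$ and $\alpha\in\NS(X)_\R$, let $u_w(\alpha)$ be the smooth function of mean zero such that
\[
w^*\Theta(\alpha)=\Theta(w^*\alpha)+dd^cu_w(\alpha).
\]
It is linear in $\alpha$.
Since $\Gamma$ preserves the canonical volume form,
\begin{equation}
\label{eq:cocycle}
u_{ww'}(\alpha)=u_w(\alpha)\circ w'+u_{w'}(w^*\alpha).
\end{equation}
Fix $\Lambda\geq2$ that bounds the Lipschitz constants of the $\sigma_i$ and their norms on $\NS(X)_\R$.
Expanding \eqref{eq:cocycle} letter by letter gives
\begin{equation}
\label{eq:crude}
L(w^{\pm1})\leq\Lambda^{|w|},\qquad \Lip u_w(\alpha)\lesssim\Lambda^{2|w|}\norm\alpha.
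\end{equation}

We use the following result of Filip--Tosatti.

\begin{theorem}[{Preferred potentials, \cite[Theorem 3]{FT}}]
\label{thm:preferred}
Let $\pi\colon X\to\P^1$ be a genus one fibration whose singular fibers have type $I_1$ or $II$.
Let $\zeta$ be a smooth closed real $(1,1)$-form with zero integral on the fibers.
Then there is a bounded function $\phi$, smooth on the union of the smooth fibers, such that $\zeta+dd^c\phi$ restricts to zero on every smooth fiber.
\end{theorem}

The next statement is a form of the estimate for parabolic automorphisms in \cite{FT}.
We prove it because the size of the error term matters to us.

\begin{proposition}[Quadratic growth]
\label{prop:twist}
Let $b$ be an $i$-block of length $a$.
There is a continuous function $g$ on $\P^1$, depending only on $i$ and the first letter of $b$, such that for every $\alpha\in\NS(X)_\R$
\begin{equation}
\label{eq:twist}
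u_b(\alpha)=a^2(\alpha\cdot E_i)\,g\circ\pi_i+O(a\norm\alpha),\qquad\norm{b^*\alpha}\lesssim a^2\norm\alpha.
\end{equation}
\end{proposition}

\begin{proof}
Write $\pi=\pi_i$ and $E=E_i$.
Let $j$ be the first letter of $b$ and $k$ the remaining index, and put $\gamma=\sigma_k\sigma_j$ and $D=E_j-E_k$.
Then $E^\perp$ is spanned by $D$ and $E$.
By \eqref{eq:action} both involutions act as $-1$ on $E^\perp/\R E$, so $\gamma^*$ acts trivially there.
It follows that $\gamma^*$ is unipotent, and that for some constant $\kappa$
\begin{equation}
\label{eq:unipotent}
(\gamma^l)^*\alpha\equiv\alpha+l\kappa(\alpha\cdot E)D\mod\R E.
\end{equation}
The bound on $\norm{b^*\alpha}$ follows, since $\NS(X)$ has rank $3$.

Let $\phi$ be given by Theorem \ref{thm:preferred} for $\zeta=\Theta(D)$.
On a smooth fiber $\gamma^*\Theta(D)$ restricts to $-dd^c(\phi\circ\gamma)$, and $\Theta(\gamma^*D)$ restricts to $-dd^c\phi$.
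Hence on the union of the smooth fibers
\[
u_\gamma(D)=h\circ\pi+\phi-\phi\circ\gamma
\]
for a bounded function $h$.
Also $u_\gamma(E)=0$, since $\gamma^*\omega_i=\omega_i$.
By \eqref{eq:cocycle} and \eqref{eq:unipotent},
\[
u_{\gamma^N}(\alpha)=\sum_{l=0}^{N-1}\big(u_\gamma(\alpha)+l\kappa(\alpha\cdot E)\,u_\gamma(D)\big)\circ\gamma^{N-1-l}.
\]
After summation by parts, the terms that involve $\phi$ contribute $O(N\norm\alpha)$.
Therefore
\[
u_{\gamma^N}(\alpha)=\tfrac12\kappa N^2(\alpha\cdot E)\,h\circ\pi+O(N\norm\alpha).
\]
In particular $g\circ\pi$, with $g=\kappa h/8$, is a uniform limit on a dense open set of functions that are continuous on $X$.
So $g$ extends continuously to $\P^1$ and the estimate holds everywhere.
This proves \eqref{eq:twist} for $b=\gamma^N$.
For $b=\sigma_j\gamma^N$ we apply \eqref{eq:cocycle} once more and use $\sigma_j^*\alpha\cdot E=\alpha\cdot E$.
\end{proof}

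There are only six functions $g$, so constants may depend on them.
Taking $\alpha=[\omega]$ in \eqref{eq:twist} and using \eqref{eq:crude}, we get for every integer $a\geq1$
\begin{equation}
\label{eq:g_upper}
|g(\pi_i(p))-g(\pi_i(p'))|\lesssim\frac1a+\Lambda^{2a}\dist(p,p').
\end{equation}

\subsection{Calculation at a loxodromic fiber}
The singularity below is the one that appears in Silverman's work on the variation of local canonical heights \cite{Silverman}; compare also \cite{Cao}.

\begin{proposition}[Logarithmic singularity]
\label{prop:singularity}
Let $g$ be as in Proposition \ref{prop:twist}.
At the image of a loxodromic fiber of $\pi_i$ there are a local coordinate $s$ on $\P^1$, centered at that point, and a constant $c_1>0$ such that
\[
g(s)-g(0)\geq\frac{c_1}{\log(1/|s|)}\qquad\text{for all small }s\neq0.
\]
\end{proposition}

\begin{proof}
We keep the notation of the previous proof.
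By Kodaira's description of a fiber of type $I_1$ \cite{Kodaira}, there is a coordinate disc $B$ over which the complement of the node is the quotient of $\{(s,z)\in B\times\C^*\}$ by $(s,z)\sim(s,sz)$ for $s\neq0$.
On a smooth fiber $\gamma$ is a product of two involutions with fixed points, so it is a translation.
Thus, after shrinking $B$, we have $\gamma(s,z)=(s,\lambda(s)z)$ with $\lambda\colon B\to\C^*$ holomorphic.
The eigenvalues at the node, along the two branches of the fiber, are $\lambda(0)^{\pm1}$.
So $|\lambda(0)|\neq1$.

By \eqref{eq:twist} and \eqref{eq:unipotent}, and since $[\omega]\cdot E=4$, the forms $N^{-2}(\gamma^N)^*\omega$ converge weakly to $\pi^*\eta$, where $\eta=c\,\omega_{FS}+16\,dd^cg$ for a constant $c$.
To identify $\eta$ on $B^*=B\setminus\{0\}$, consider
\[
H(s,z)=\frac{(\log|z|)^2}{\log(1/|s|)}.
\]
The difference $H(s,sz)-H(s,z)=-2\log|z|-\log|s|$ is pluriharmonic.
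So $dd^cH$ descends to a closed form over $B^*$, with constant fiber integral $d>0$.
Moreover $N^{-2}(\gamma^N)^*dd^cH$ converges locally smoothly to $\pi^*dd^cG$, where $G(s)=H(s,\lambda(s))$.

Over a small disc in $B^*$, choose real coordinates $v\in\R^2/\Z^2$ on the fibers in which $\gamma(s,v)=(s,v+\tau(s))$.
Let $\zeta$ be a smooth $2$-form with constant fiber integral $I$, and let $\chi(s)$ be a test function.
Since $(\gamma^N)^*dv=dv+N\,d\tau$, we have
\[
\int(\gamma^N)^*\zeta\wedge\chi\,dv_1\wedge dv_2=N^2I\int\chi\,d\tau_1\wedge d\tau_2+O_{\zeta,\chi}(N).
\]
Applying this to $\zeta=\omega$ and to $\zeta=dd^cH$ gives $\eta/4=dd^cG/d$ on $B^*$.

Hence $g-G/(4d)$ is the sum of a smooth function on $B$ and a bounded harmonic function on $B^*$.
It is therefore smooth across $0$, and
\[
g(s)-g(0)=\frac{(\log|\lambda(s)|)^2}{4d\,\log(1/|s|)}+O(|s|).\qedhere
\]
\end{proof}

\section{The upper bound}
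\label{sec:upper}

\paragraph{Outline of section}
We expand the canonical potential along the word of its class and prove \eqref{eq:upper}.
The resulting compactness of the family of canonical currents is used in the next section.

\subsection{Expansion of the potential}

\subsubsection{Uniqueness and continuity}
We recall the argument of Sibony--Verbitsky and Filip--Tosatti in our notation.
Let $\alpha$ be normalized and irrational, with $w_k,b_k,\alpha_k$ as in \S\ref{sssec:down}.
Since $\alpha$ is nef, it contains a closed positive current $T=\Theta(\alpha)+dd^c\vp$, with $\vp$ of mean zero.
Write $(w_k)_*T=\Theta(\alpha_k)+dd^c\psi_k$ with $\psi_k$ of mean zero, so that
\[
\vp=u_{w_k}(\alpha_k)+\psi_k\circ w_k.
\]
Positivity gives $\Delta_\omega\psi_k\geq-C|\alpha_k|$, and then Green's formula gives $\norm{\psi_k}_{L^1}\lesssim|\alpha_k|\to0$.
Since $w_k$ preserves volume, \eqref{eq:cocycle} yields
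\[
\vp=\lim_{k\to\infty}u_{w_k}(\alpha_k)=\sum_{k\geq0}u_{b_{k+1}}(\alpha_{k+1})\circ w_k\qquad\text{in }L^1.
\]
So $T=T_\alpha$ is unique, and in particular $w_*T_\alpha=T_{w_*\alpha}$ for all $w\in\Gamma$.
By \eqref{eq:twist} and \eqref{eq:theta}, the $k$-th term of the series is $O(q_k^{-2})$, so the series converges uniformly.
By scaling, $\vp_\beta$ is continuous and $\norm{\vp_\beta}_\infty\lesssim|\beta|$ for every irrational boundary class $\beta$.

\subsubsection{The potential at the start of an excursion}
We now have
\begin{equation}
\label{eq:renormalize}
\vp_\alpha=u_{w_k}(\alpha_k)+\vp_{\alpha_k}\circ w_k.
\end{equation}
Likewise $\vp_{\alpha_k}=u_{b_{k+1}}(\alpha_{k+1})+\vp_{\alpha_{k+1}}\circ b_{k+1}$, and the last term is $O(\theta_k^2)$.
Put $t_k=a_{k+1}^2\theta_k^2\asymp q_k^{-2}$.
Then \eqref{eq:twist} gives a constant $C_1>0$ such that
\begin{equation}
\label{eq:excursion}
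\norm{\vp_{\alpha_k}-t_k\,g\circ\pi_{i(k)}}_\infty\leq\frac{C_1t_k}{a_{k+1}},
\end{equation}
where $g$ is the function attached to $b_{k+1}$.

\subsection{Proof of the upper bound}
Let $n=n_k+j$ with $1\leq j\leq a_{k+1}$, and let $\dist(p,p')\leq r$.
Combine \eqref{eq:renormalize}, \eqref{eq:excursion} and \eqref{eq:crude} with \eqref{eq:g_upper} for $a=j$.
This gives
\[
|\vp_\alpha(p)-\vp_\alpha(p')|\lesssim\Lambda^{2n_k}r+\frac1{q_k^2}\Big(\frac1j+\Lambda^{2j+n_k}r+\frac1{a_{k+1}}\Big)\lesssim\delta_n+\Lambda^{2n}r.
\]
For $r=(4\Lambda^2)^{-n}$ we obtain $m_\alpha(r)\lesssim\delta_n$ by \eqref{eq:delta_bounds}.
This proves \eqref{eq:upper}. \qed

\subsubsection{Compactness}
\label{sssec:compact}
Since $\delta_n\leq1/n$, the potentials of normalized classes are equicontinuous.
Let $\cK$ be the closure in $\NS(X)_\R\times C^0(X)$ of the set of pairs $(\alpha,\vp_\alpha)$, where $\alpha$ is an irrational boundary class with $|\alpha|=1$.
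Then $\cK$ is compact.
We regard its elements as closed positive currents $\Theta(\alpha)+dd^c\vp$ in boundary classes.

\section{Entire curves and growth of derivatives}
\label{sec:entire}

\paragraph{Outline of section}
We attach entire curves to sequences of automorphisms and determine which canonical currents can vanish on them.
We then show that a long block multiplies the Lipschitz constant by an exponential factor, and deduce Theorem \ref{thm:lipschitz}.

\subsection{Limit curves}

\subsubsection{Setup}
\label{sssec:rescale}
There is $\rho>0$ such that for every unit tangent vector $v$ of $X$ there is a holomorphic map $\iota$ from the unit disc to $X$ with $\iota'(0)=\rho v$ and $|\iota'|\leq1$.
For $w\in\Gamma$, choose $v$ with $|Dw(v)|=L(w)$ and put
\[
\xi_w(z):=w\big(\iota(z/L(w))\big),\qquad|z|<L(w).
\]
Then $|\xi_w'|\leq1$ and $|\xi_w'(0)|=\rho$.
So along any sequence with $L(w)\to\infty$, a subsequence of the $\xi_w$ converges locally uniformly to a nonconstant holomorphic map $\xi\colon\C\to X$.
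If all the words in the sequence have last letter $i$, we call $\xi$ an \emph{$i$-limit curve}.

For $T=\Theta(\alpha)+dd^c\vp$ with $\vp$ continuous, the pullback is $\xi^*T=\xi^*\Theta(\alpha)+dd^c(\vp\circ\xi)$.
It depends weakly continuously on $(\alpha,\vp,\xi)$.

\subsubsection{Mass on rescaled discs}
The function $m_\alpha$ is nondecreasing and subadditive, so $m_\alpha(Rr)\leq(R+1)m_\alpha(r)$.
Integrating against a cutoff function on $\{|z|<2r\}$ shows that $\iota^*T_\alpha$ has mass $O(m_\alpha(r))$ on $\{|z|<r\}$, for $r<1/2$.
Since $w^*T_{w_*\alpha}=T_\alpha$, we obtain for every normalized $\alpha$
\begin{equation}
\label{eq:mass}
\int_{|z|<R}\xi_w^*T_{w_*\alpha}\lesssim(R+1)\,m_\alpha\big(1/L(w)\big)\qquad\text{if }L(w)>2R.
\end{equation}

The use of Liouville's theorem in the next proof goes back to the study of Green currents in \cite{DS}.

\begin{proposition}[Transversality]
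\label{prop:transverse}
Let $\xi$ be an $i$-limit curve.
Let $T'$ be a closed positive current with continuous potentials, in a boundary class whose smallest root is in position $i$.
Then $\xi^*T'\neq0$.
In particular, $\pi_i\circ\xi$ is not constant.
\end{proposition}

\begin{proof}
Let $\xi=\lim\xi_w$ along a sequence of words $w$ with last letter $i$.
We may assume that they also share their first letter.
Fix a normalized irrational boundary class $\beta$ whose largest root is not in the position of that first letter.
By Lemma \ref{lem:up}, $|w_*\beta|\geq|\beta|$ and the largest root of $w_*\beta$ is in position $i$.
Along a subsequence, $T_{w_*\beta}/|w_*\beta|$ converges in $\cK$ to a current $T$.
Since $m_\beta(r)\to0$ as $r\to0$, \eqref{eq:mass} shows that $\xi^*T=0$.

The $i$-th root is a largest root of $[T]$ and a smallest root of $[T']$.
The three roots of a boundary class are never all equal, so $[T]$ and $[T']$ are not proportional.
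Their sum is therefore ample, and $T+T'=\omega'+dd^c\psi$ with $\omega'$ K\"ahler and $\psi$ continuous.

Suppose that $\xi^*T'=0$.
Then $dd^c(-\psi\circ\xi)=\xi^*\omega'\geq0$.
A bounded subharmonic function on $\C$ is constant, so $\xi^*\omega'=0$.
This is impossible because $\xi$ is not constant.
For the last assertion take $T'=\omega_i$.
\end{proof}

\subsection{Adding a long block}

\begin{proposition}[Expansions multiply]
\label{prop:multiply}
There is $A\geq1$ with the following property.
If $w\in\Gamma$ has last letter $i$ and $L(w)\geq A$, and $b$ is an $i$-block of length $a\geq A$, then
\[
L(bw)\geq e^{a/A}L(w).
\]
\end{proposition}

\begin{proof}
Otherwise there is a sequence of pairs $(w,b)$ along which
\[
L(w)\to\infty,\qquad a\to\infty,\qquad L(bw)\leq e^{o(a)}L(w).
\]
We may assume that $i$ and the function $g$ attached to $b$ are fixed, and that $\xi_w$ converges to an $i$-limit curve $\xi$.
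Put
\[
f_w=\pi_i\circ\xi_w,\qquad V=\frac1{4a^2}\,u_b([\omega])\circ\xi_w.
\]
By \eqref{eq:twist} there is a constant $C_2$ with
\begin{equation}
\label{eq:V}
|V-g\circ f_w|\leq C_2/a.
\end{equation}

We first bound the gradient of $V$ from above.
We have
\[
4a^2\,dd^cV=(b\circ\xi_w)^*\omega-\xi_w^*\Theta(b^*[\omega]).
\]
Here $|(b\circ\xi_w)'|\leq L(bw)/L(w)\leq e^{o(a)}$ and $\norm{b^*[\omega]}\lesssim a^2$.
So $V$ is bounded and $|\Delta V|\leq e^{o(a)}$.
The interior gradient estimate for the Laplacian gives
\begin{equation}
\label{eq:gradient}
|\nabla V|\leq e^{o(a)}\qquad\text{on each fixed compact subset of }\C.
\end{equation}

We now find two exponentially close points at which the values of $V$ differ by at least $1/a$.
By Proposition \ref{prop:transverse}, the meromorphic function $f=\pi_i\circ\xi$ is not constant.
By Picard's theorem it omits at most two values.
So there is $z_0\in\C$ such that the fiber over $f(z_0)$ is loxodromic.
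In the coordinate $s$ of Proposition \ref{prop:singularity}, $f$ has a zero at $z_0$, of some order $d\geq1$.
By Hurwitz's theorem, on a fixed small disc around $z_0$ we eventually have $f_w=P_wh_w$.
Here $P_w$ is a monic polynomial of degree $d$ whose zeros tend to $z_0$, and $|h_w|$ is bounded below by a positive constant.

Let $z$ be a zero of $P_w$, and let $\ve>0$.
By Cauchy's estimate for the leading coefficient, there is $z'$ with $|z'-z|=e^{-\ve a}$ and $|P_w(z')|\geq e^{-d\ve a}$.
So $f_w(z')$ tends to $0$, and eventually $|f_w(z')|\geq e^{-2d\ve a}$.
Proposition \ref{prop:singularity} and \eqref{eq:V} give
\[
V(z')-V(z)\geq\frac{c_1}{2d\ve a}-\frac{2C_2}{a}.
\]
Fix $\ve$ so small that the right side is at least $1/a$.
Then \eqref{eq:gradient} yields $1/a\leq e^{o(a)-\ve a}$, which is false for large $a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lipschitz}}
The upper bound is \eqref{eq:crude}.

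\subsubsection{The cohomological bound}
Let $w$ be a reduced word.
Choose $\beta$ as in Lemma \ref{lem:up}, with roots $1,\sqrt2,1+\sqrt2$ in a suitable order, and let $R$ be the largest root of $w_*\beta$.
There is a constant $C$ such that $C[\omega]-\beta$ is nef, so
\begin{equation}
\label{eq:cohomological}
L(w)^2\gtrsim\int_Xw^*\omega\wedge\omega=|w_*[\omega]|\gtrsim|w_*\beta|\geq R^2.
\end{equation}
By Lemma \ref{lem:up}(ii), $R\geq|w|$.
So there is $\ell_0\geq1$ such that $L(w)\geq A$ whenever $|w|\geq\ell_0$.

\subsubsection{Cutting into blocks}
Let $w=\sigma_{i_n}\cdots\sigma_{i_1}$ be reduced, with $n\geq2$.
Let $i_0$ be the letter different from $i_1$ and $i_2$, and let $w'$ be a reduced word of length $\ell_0$ with last letter $i_0$.
Then $ww'$ is reduced and $L(ww')\lesssim L(w)$.

Start a new piece of $w$ at each index $l\in\{1,\dots,n-1\}$ with $i_{l-1}\neq i_{l+1}$.
Note that $l=1$ is such an index.
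Let $S$ be the number of pieces.
The piece that starts at $l$ alternates between $i_l$ and $i_{l+1}$, so it is an $i_{l-1}$-block.

Apply Lemma \ref{lem:up}(iii) to $ww'$ at every second starting index.
With \eqref{eq:cohomological}, this gives
\begin{equation}
\label{eq:many}
\log L(ww')\geq\tfrac12S\log2-O(1).
\end{equation}
Next, append the pieces to $w'$ one at a time.
A piece of length $a\geq A$ increases $\log L$ by at least $a/A$, by Proposition \ref{prop:multiply}.
A shorter piece decreases it by at most $A\log\Lambda$.
The short pieces have total length at most $AS$, so
\begin{equation}
\label{eq:few}
\log L(ww')\geq\frac nA-(1+A\log\Lambda)S.
\end{equation}
Adding a suitable multiple of \eqref{eq:many} to \eqref{eq:few} eliminates $S$.
We obtain $\log L(w)\geq cn-O(1)$ with $c>0$. \qed

\section{The lower bound}
\label{sec:lower}

\paragraph{Outline of section}
We prove \eqref{eq:lower}, first at the scales that separate two excursions and then inside a long excursion.
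This completes the proof of Theorem \ref{thm:main}.

\subsection{Between excursions}

\begin{proposition}[Concentration of mass]
\label{prop:between}
There is $c>0$ such that $q_k^{-2}\lesssim m_\alpha(e^{-cn_k})$ for every normalized irrational $\alpha$ and every $k\geq0$.
\end{proposition}

\begin{proof}
The case $k=0$ is trivial, since $m_\alpha(1)\geq1$.
For $k\geq1$, Theorem \ref{thm:lipschitz} gives $1/L(w_k)\lesssim e^{-cn_k}$.
So it suffices to show that
\[
|\alpha_k|\lesssim m_\alpha\big(1/L(w_k)\big).
\]
Suppose instead that $m_\alpha(1/L(w_k))/|\alpha_k|\to0$ along a sequence of pairs $(\alpha,k)$.
Since $m_\alpha(r)\geq r$ and $|\alpha_k|\lesssim1$, we have $L(w_k)\to\infty$.
We may assume that $i(k)=i$ is fixed.
By \S\ref{sssec:down}, $w_k$ has last letter $i$ and the smallest root of $\alpha_k$ is in position $i$.

Along a subsequence, $\xi_{w_k}$ converges to an $i$-limit curve $\xi$, and $T_{\alpha_k}/|\alpha_k|$ converges in $\cK$ to a current $T'$.
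Dividing \eqref{eq:mass} by $|\alpha_k|$ shows that $\xi^*T'=0$.
This contradicts Proposition \ref{prop:transverse}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:main}}
Let $n=n_k+j$ with $1\leq j\leq a_{k+1}$.
Take $c_1$ in Proposition \ref{prop:singularity} valid for all six functions $g$, and $C_1$ as in \eqref{eq:excursion}.
Fix $\ve>0$ with $c_1/\ve\geq4C_1$.
Let $K\geq1$ be a large constant, depending only on $X$.

\subsubsection{The case $j<K(n_k+1)$}
Here $n\leq(K+1)(n_k+1)$.
So Proposition \ref{prop:between} and subadditivity give
\[
\delta_n\leq q_k^{-2}\lesssim m_\alpha(e^{-cn_k})\lesssim m_\alpha\big(e^{-cn/(K+1)}\big).
\]

\subsubsection{The case $j\geq K(n_k+1)$}
Take a fixed local section of $\pi_{i(k)}$ through a smooth point of a loxodromic fiber.
Let $p$ and $p'$ be its points over $s=0$ and $s=e^{-\ve j}$.
For large $K$ these are defined, and Proposition \ref{prop:singularity} applies.
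Using \eqref{eq:excursion} and $j\leq a_{k+1}$, we get
\[
\vp_{\alpha_k}(p')-\vp_{\alpha_k}(p)\geq t_k\Big(\frac{c_1}{\ve j}-\frac{2C_1}{a_{k+1}}\Big)\geq\frac{2C_1t_k}{j}\gtrsim\delta_n.
\]
The distance $r$ between $w_k^{-1}(p)$ and $w_k^{-1}(p')$ satisfies $r\lesssim\Lambda^{n_k}e^{-\ve j}$.
By \eqref{eq:renormalize} and \eqref{eq:crude},
\[
\delta_n\lesssim m_\alpha(r)+\Lambda^{2n_k}r.
\]
If $K\geq6\ve^{-1}\log\Lambda$, then $\Lambda^{2n_k}r\lesssim e^{-\ve j/2}\leq e^{-\ve n/4}$.
Hence $\delta_n\lesssim m_\alpha(e^{-\ve n/4})$.

In both cases we obtain \eqref{eq:lower}. \qed

\section{Applications}
\label{sec:applications}

\paragraph{Outline of section}
We deduce Theorem \ref{thm:holder} and the three corollaries from Theorem \ref{thm:main}.

\subsection{The H\"older criterion}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
We have $\Hol(\alpha)=\liminf_{r\to0}\log m_\alpha(r)/\log r$.
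Since $m_\alpha$ is monotone, Theorem \ref{thm:main} gives
\[
\Hol(\alpha)\asymp\vartheta'(x):=\liminf_{n\to\infty}\frac{\log(1/\delta_n)}n.
\]
Taking $n=n_k$, for which $1/\delta_n=q_{k-1}q_k$, shows that $\vartheta'\leq2\vartheta$.

Conversely, let $n=n_k+j$ and $\tau=j/a_{k+1}$, so that $n=(1-\tau)n_k+\tau n_{k+1}$.
We have $(1-\tau)q_k+\tau q_{k+1}\leq2(jq_k+q_{k-1})\leq2/\delta_n$.
By concavity of the logarithm,
\[
\frac{\log(2/\delta_n)}n\geq\frac{(1-\tau)\log q_k+\tau\log q_{k+1}}{(1-\tau)n_k+\tau n_{k+1}}\geq\min\Big(\frac{\log q_k}{n_k},\frac{\log q_{k+1}}{n_{k+1}}\Big).
\]
So $\vartheta'\geq\vartheta$.
The last assertion of the theorem follows because $T_\alpha$ is the only closed positive current in $\alpha$.
\end{proof}

\subsection{Typical and extreme classes}

\begin{proof}[Proof of Corollary \ref{cor:typical}]
If the $a_k$ are bounded then $\vartheta(x)>0$.
Such $x$ form a set of Hausdorff dimension one \cite{Jarnik}.

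For almost every $x$ we have three classical facts.
First, $k^{-1}\log q_k$ converges to L\'evy's constant.
Second, for every $\ve>0$ we have $a_k\leq k(\log k)^{1+\ve}$ for large $k$; see \cite{Khinchin} for both.
Third, $n_k-\max_{l\leq k}a_l\sim k\log k/\log2$, by Diamond--Vaaler \cite{DV}.
In particular $\vartheta(x)=0$.
For large $k$ and $n_k<n\leq n_{k+1}$, they also give
\[
\log(1/\delta_n)\asymp k,\qquad k\log k\lesssim n\lesssim k(\log k)^{1+\ve}.
\]
Thus $n/(\log n)^{1+\ve}\lesssim\log(1/\delta_n)\lesssim n/\log n$ for large $n$.
Since $\ve$ is arbitrary, (i) follows from Theorem \ref{thm:main}.

For (ii), suppose that $\vp_t$ is bounded in $C^\nu$ along a sequence $t\to0$.
A subsequential limit is then a H\"older potential of a closed positive current in $\alpha$.
This is impossible when $\vartheta(x)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:optimal}]
The first assertion follows from \eqref{eq:upper} and $\delta_n\leq1/n$.
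For the second we prescribe the lengths of the cusp excursions, as is done for the volume function in \cite{FLT}.
Let $C$ be the constant in Theorem \ref{thm:main}, and build $x$ by alternating two steps.

In the first step, append so many partial quotients equal to $1$ that $\log q_k\geq n_k/3$.
This is possible because the logarithm of the golden ratio exceeds $1/3$.
For $r=e^{-Cn_k}$, \eqref{eq:upper} gives $m_\alpha(r)\leq Cr^{1/(3C)}$, which is at most $r^{1/(4C)}$ once $n_k$ is large.

In the second step, append a single partial quotient $a_{k+1}$, and put $n=n_{k+1}$ and $r=e^{-n/C}$.
By \eqref{eq:lower}, $m_\alpha(r)\gtrsim1/(nq_k^2)$.
On the other hand $\mu(r)=o(1/n)$ as $a_{k+1}\to\infty$.
So we can choose $a_{k+1}$ with $m_\alpha(r)\geq k\,\mu(r)$.
\end{proof}

\subsection{Green currents}

\begin{proof}[Proof of Corollary \ref{cor:green}]
The statement is invariant under conjugation, so we may assume that $f$ is cyclically reduced, of length $\ell=\ell(f)$.
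By the Gromov--Yomdin theorem, $e^{h(f)}$ is the spectral radius of $f^*$.
So $f$ contains all three letters, since blocks act with polynomial growth.
The Green current is $T_\alpha$, where $f^*\alpha=e^{h(f)}\alpha$.
The ray of $\alpha$ is irrational because $f^*$ is an automorphism of a lattice.

Choose $\beta$ as in Lemma \ref{lem:up} for the word $f^{-1}$, not on the line contracted by $f^*$.
The rays of $(f^{-N})_*\beta=(f^N)^*\beta$ converge to the ray of $\alpha$.
By Lemma \ref{lem:up}(i), the word of $(f^{-N})_*\beta$ begins with $f^N$.
Any finite number of letters of the word of a class is locally constant near $\alpha$.
So the word of $\alpha$ is the periodic repetition of $f$.

It follows that the partial quotients are bounded, and that after $N\ell$ letters the class is $e^{-Nh(f)}\alpha$.
Since $|\alpha_k|\asymp q_k^{-2}$, we get $\vartheta(x)=h(f)/(2\ell)$, and Theorem \ref{thm:holder} applies.

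For the last assertion take $f=\sigma_1(\sigma_2\sigma_3)^N$.
Its entropy is positive by Lemma \ref{lem:up}(iii), and it is $O(\log N)$ by \eqref{eq:twist}.
On the other hand $\ell(f)=2N+1$.
\end{proof}

\end{document}
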